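\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\makeatletter
\def\part{\@startsection{part}{0}%
  \z@{\linespacing\@plus\linespacing}{.5\linespacing}%
  {\normalfont\bfseries\centering}}
\makeatother

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}\newcommand{\cX}{\mathcal X}
\newcommand{\cW}{\mathcal W}\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\fm}{\mathfrak m}\newcommand{\fq}{\mathfrak q}
\newcommand{\tW}{\widetilde{\mathcal W}}\newcommand{\bW}{\overline W}
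\newcommand{\bX}{\overline{\mathcal X}}
\newcommand{\sD}{\sqrt D}\newcommand{\ve}{\varepsilon}
\newcommand{\PTD}{\mathcal D\theta}
\newcommand{\unit}{\mathrm{unit}}
\DeclareMathOperator{\Lie}{Lie}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Theta derivatives modulo $p$]{Theta derivatives modulo $p$ and the bad
primes of Teichm\"uller curves in genus two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
M\"oller and Zagier showed that the Teichm\"uller curves $W_D$ in genus two are
cut out by a product of theta derivatives. We study this equation in
characteristic $p$, for fundamental discriminants $D$.

In Part I we determine the semistable reduction of $W_D$ at every odd prime
whose square divides none of the numbers $(D-b^2)/4$. It consists of a curve of
Jacobians, classical modular curves and quotients of Fermat curves.

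In Part II we determine the bad primes. For every $D>17$, the curve $W_D$ with
its cusps has potentially good reduction exactly at the odd primes dividing none
of the numbers $(D-b^2)/4$. For large $D$ the same holds without the cusps, and
the bad primes over $\QQ$ are exactly the divisors of the number $N(D)$ found
experimentally by Kumar and Mukamel.
\end{abstract}
\maketitle
\tableofcontents

\part*{Introduction}

The Weierstrass curve $W_D$ parametrizes curves of genus two whose Jacobian has
real multiplication by the order of discriminant $D$ and which carry an
eigenform with a double zero. Its components are the Teichm\"uller curves of
Calta and McMullen. The main theorem of M\"oller and Zagier \cite{MZ} identifies
$W_D$ with the zero locus of a Hilbert modular form $\PTD$, a product of six
theta derivatives. From this description they deduce, for fundamental $D$, that
the locus is smooth and avoids the products of elliptic curves. These are
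statements over $\CC$. But $\PTD$ has integral Fourier coefficients, and in this
paper we find the primes at which $W_D$ degenerates and describe the
degeneration.

Throughout, $D>1$ is a fundamental discriminant. For $b\equiv D \pmod 2$ with
$|b|<\sD$ put
\[
 N_b=\frac{D-b^2}4,\qquad\text{and let}\qquad M(D)=\prod_{b\ge0}N_b .
\]
Kumar and Mukamel \cite{KM} computed equations for $W_D$ with $D<100$. They
found, for $D=21,44,53,56,60,61$, that every bad prime of the completed curve
$\bW_D$ divides an integer $N(D)$ having the same prime factors as $2DM(D)$, and
they made a similar observation for the cusps of several curves of genus zero.
Earlier, Bouw and M\"oller \cite{BM} had found integral models for $D=13$ and
$17$, and Mukamel \cite{Mu21} has studied equations modulo $p$ for square
discriminants. The general results on $W_D$ modulo $p$ in \cite{BM,Bo,BL}
exclude a finite set of primes which is not determined there.

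\medskip
{\bf Reduction of the theta derivative.}
If an odd prime $p$ divides $N_b$, then $\PTD$ vanishes modulo $p$ on part of
the product locus and on part of the boundary. Resolving this gives an analogue
for $W_D$ of the theorem of Deligne and Rapoport on $X_0(p)$.
\begin{itemize}
\item If $p$ is odd and $p^2$ divides no $N_b$, then $W_D$ has a semistable
reduction made of a smooth curve of Jacobians, of modular curves of level
$2N_b/p$, and of Fermat quotients $X^c=z^{b-a}(1-z)^{2a}$ with $b^2-4ac=D$ and
$p\mid a$. The first two kinds of curves meet at the zeros of the derivative of
a Jacobi theta constant (Theorem~\ref{thm:ss}).
\end{itemize}

\medskip
{\bf The bad primes.}
The following statements concern all primes, including $2$ and those whose
square divides some $N_b$.
\begin{itemize}
\item For $D>17$, the curve $\bW_D$ marked by its cusps has potentially good
reduction at $p$ if and only if $p\nmid 2M(D)$ (Theorem~\ref{thm:marked}).
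\item There is an effective constant $D_0$ such that for $D>D_0$ the same is
true for the unmarked curve $\bW_D$ (Theorem~\ref{thm:compact}).
\item For $D>D_0$, the curve $\bW_D$ over $\QQ$ has bad reduction at $p$ if and
only if $p\mid 2DM(D)$ (Corollary~\ref{cor:Q}).
\end{itemize}
The bound $17$ is sharp, since for $D\le17$ the components are rational with at
most three cusps. The last two statements also need a lower bound on $D$: the
curve $\bW_{53}$ has good reduction at $7=N_5$, for a reason given in
\S\ref{sec:ss}.

The hardest case is that of large $p$, where the new components may all be
rational and one has to find a loop in the special fibre. If there is no loop,
the curve of Jacobians falls into many components of small degree. We exclude
this with an auxiliary polynomial, which would give the Gauss--Manin connection
a horizontal subbundle of impossible degree.

We do not determine the semistable reduction when $p=2$ or when $p^2$ divides
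some $N_b$. We have not computed $D_0$, and we do not treat non-fundamental
discriminants.

\part*{Part I: The theta derivative modulo $p$}

After fixing the integral model in \S\ref{sec:model}, we solve the equation
$\PTD=0$ locally, in the interior in \S\ref{sec:interior} and at the boundary
in \S\ref{sec:boundary}. The pieces are assembled in \S\ref{sec:ss}.

\section{Integral models and theta derivatives}\label{sec:model}

\subsection{The curves $W_D$}\label{sec:known}
Let $K=\QQ(\sD)$, with ring of integers $\cO$ and conjugation $\sigma$. The
curve $W_D\subset\cM_2$ is defined over $\QQ$. We use the following results.
\begin{itemize}
\item[(a)] In the complex Hilbert modular surface, $W_D$ is the zero locus of
$\PTD$ and is disjoint from the product locus \cite[Theorems 9.1, 12.2]{MZ}.
\item[(b)] $W_D$ is irreducible unless $D\equiv1\pmod8$. In that case it has two
homeomorphic components, distinguished by a spin invariant \cite{McM,BM}.
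\item[(c)] Its orbifold Euler characteristic is $-9\zeta_K(-1)$ \cite{Ba}. The
number of its elliptic points is $O(D^{1/2+\ve})$, by the class number formula
for it in \cite{Mu14}.
\end{itemize}
We say that $\bW_D$ has \emph{potentially good reduction} at $p$ if each
geometric component has a smooth proper model over the integers of a finite
extension of $\QQ_p$. For the \emph{marked} curve we ask in addition that the
cusps extend to disjoint sections.

\subsection{The Hilbert modular surface}
Let $R$ be the ring of integers of a finite extension of
$\widehat{\QQ_p^{\rm nr}}$, with a fixed embedding $\cO\subset R$, maximal ideal
$\fm$ and residue field $k$. We enlarge $R$ whenever necessary. Let $\cX$ be the
moduli stack over $R$ of principally polarized abelian surfaces $A$ with real
multiplication by $\cO$ and with a line $\ell\subset\Lie A$, such that $\cO$
acts through $\sigma$ on $\ell$ and through the identity on $\Lie A/\ell$. It is
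smooth of relative dimension two \cite{PR}, and $\ell$ is determined by $A$ and
the action on the ordinary locus. Let
\[
 \cL\subset\cE\subset\cH=H^1_{\rm dR}(A)
\]
be the annihilator of $\ell$ and the Hodge bundle. Locally $\cH$ is free of rank
two over $\cO\otimes\cO_{\cX}$ \cite{Ra,DP}. So the part of $\cH$ on which $\cO$
acts through the identity is a horizontal subbundle $\mathcal V\supset\cL$ of
rank two.

If $A=E_1\times E_2$ is a polarized product, then $\sD$ acts by a matrix
\begin{equation}\label{eq:matrix}
 \begin{pmatrix} b&2\phi^\vee\\ 2\phi&-b\end{pmatrix},\qquad
 \phi:E_1\to E_2,\quad \deg\phi=N_b .
\end{equation}
Exchanging the factors changes the sign of $b$. For odd $p$ we put
\[
 I=\{\,b : b\equiv D \ (\mathrm{mod}\ 2),\ |b|<\sD,\ b\equiv\sD\ (\mathrm{mod}\ \fm)\,\}.
\]
This set is empty or consists of all $b$ with $|b|<\sD$ in one class modulo
$2p$, and $p\mid N_b$ if and only if $b$ or $-b$ lies in $I$.

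\subsection{The boundary}
The cusps of $\cX$ correspond to the classes of ideals $\Lambda$. Near a cusp,
$A$ is the quotient of the torus with character group $\Lambda$ by periods
$q^{vw}$ ($v,w\in\Lambda$), which are the coordinates of $\Spec R[\Lambda^2]$.
The line $\ell$ is spanned by the map $r:\Lambda\to R$ proportional to
$v\mapsto v^\sigma$, scaled to be non-zero modulo $\fm$. We write $r_i=r(v_i)$.

Put $n(v)=vv^\sigma/{\rm N}\Lambda$. Adapting the language of Conway's topograph
\cite{Co}, we call a basis $(v_1,v_2)$ of $\Lambda$ with $n(v_1)n(v_2)<0$ an
\emph{edge}, and a member of an edge a \emph{region}. A triple with
$v_1+v_2+v_3=0$ which contains an edge, and hence exactly two, is a
\emph{corner}. All of these are taken up to signs, order and scaling by
$K^\times$. The cones $\{\alpha:\tr(\alpha v_iv_j)\le0\text{ for }i\ne j\}$ of
the corners form the fan of \cite[Theorem 11.5]{MZ}. Let $\bX$ be the toroidal
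compactification over $R$ for this fan (\cite{Ra}; see \cite[\S2]{Di} for
ramified $p$). Its boundary has a rational curve for each edge and a crossing
point for each corner, and we use the same words for these. The stabilizers
along the boundary are $\pm1$.

A form $[a,b,c]$ of discriminant $D$ with $a>0>c$ defines the edge with
$v_2/v_1=(b-\sD)/2a$. Every edge arises from exactly two forms, $[a,b,c]$ and
$[-c,-b,-a]$. We have $|n(v_1)|=a$, $|n(v_2)|=|c|$, $ac=-N_b$ and
\begin{equation}\label{eq:ratio}
 \frac{r_2}{r_1}=\frac{b+\sD}{2a},\qquad \frac{r_1}{r_2}=\frac{b-\sD}{2c}.
\end{equation}
The edges containing $v_1$ are the $[a,b+2ja,*]$ with $|b+2ja|<\sD$. We call
their union the \emph{chain} of $v_1$.

Put $x=q^{v_1^2}$, $y=q^{v_2^2}$, $z=q^{v_1v_2}$ and $g=\gcd(a,c)$. Then
$\Spec R[\Lambda^2]$ is the torus $x^cy^a=z^b$. It has coordinates $s,t$ with
\begin{equation}\label{eq:st}
 z=s^g,\qquad x=t^{a/g}s^{*},\qquad y=t^{|c|/g}s^{*},
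\end{equation}
and the \emph{open edge} is $t=0$, $s\in\mathbb G_m$. At a corner we use
$u_3=q^{-v_1v_2}$, $u_1=q^{-v_2v_3}$ and $u_2=q^{-v_3v_1}$.

Each edge carries $g$ cusps of $W_D$ \cite[Theorem 10.1]{MZ}. So there are
$O(D^{1+\ve})$ cusps, and by (b), (c) and $\zeta_K(-1)\gg D^{3/2}$ each
component of $\bW_D$ has genus $\gg D^{3/2}$.

\subsection{Theta derivatives}\label{sec:theta}
We normalize the gradients $\nabla\theta$ of the six odd theta functions to have
primitive integral expansions. Then $\PTD$ is, up to a constant, the product of
the six functions $\vartheta=\nabla\theta\cdot r$, where $r$ spans $\ell$. At a
cusp the odd characteristics come in pairs, indexed by the non-zero classes
$\mu\in\Lambda/2\Lambda$, and
\[
 \vartheta^\pm_\mu=\sum_{v\in\mu/\pm1}(-1)^{\nu_\pm((v-v_0)/2)}\,r(v)\,q^{v^2/8}.
\]
Here $v_0\in\mu$, and $\nu_\pm:\Lambda\to\ZZ/2$ are the two linear forms with
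$\nu_\pm(v_0)=1$. We divide these series by their leading monomials and put
$F_\mu=\vartheta^+_\mu\vartheta^-_\mu$.

Along an open edge we index the classes of $v_1$, $v_2$, $v_1+v_2$ by $1$, $2$,
$12$. Collecting terms gives
\begin{align}
 \vartheta_1^\pm&=r_1G_1^\pm\pm r_2\,y^{1/2}(z^{1/2}-z^{-1/2})\,G_2^\pm,
   \label{eq:F1}\\
 F_{12}&=(r_1+r_2)^2z-(r_1-r_2)^2+O(x,y),\qquad
 F_{12}|_{z=1}=4r_1r_2\cdot\unit, \label{eq:F12}
\end{align}
where $G_1^\pm$ and $G_2^\pm$ have integer coefficients and are congruent to $1$
and $2$ modulo $(x,y^{1/2})$. There is a symmetric formula for
$\vartheta_2^\pm$. The last equality is the factorization of a theta function on
the product locus $z=1$; compare \cite[Theorem 12.3]{MZ}.

At a corner we index the class of $v_i$ by $i$. The vector
$-(2j+1)v_1-(2i+1)v_2$ contributes to $\vartheta_3^\pm$ the monomial
$u_1^{i(i+1)/2}u_2^{j(j+1)/2}u_3^{(i-j)^2/2}$, and $\vartheta_3^+$ and
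$\vartheta_3^-$ differ by the sign of $u_3^{1/2}$. The terms with $i=j$ are
multiples of $r_3$. Hence
\begin{equation}\label{eq:F3}
 F_3=r_3^2\,G-u_3\,G',\qquad G(0)=1,\quad G'(0)=(r_1-r_2)^2,
\end{equation}
where $G\in\ZZ[[u_1,u_2]]$ and the coefficients of $G'$ are integral
combinations of products $r(v)r(v')$ with $v\equiv v'\equiv v_3\pmod{2\Lambda}$.

For odd $p$, the $q$-expansion principle \cite{FC} makes the even theta
constants and the odd gradients sections of $(\det\cE)^{1/2}$ and
$\cE\otimes(\det\cE)^{1/2}$ on the Siegel threefold of level $8$ over $R$. (The
square root can be avoided locally by multiplying by an even theta constant.)
The product of the squares of the even ones is a unit times Igusa's form
$\chi_{10}$, which in the interior vanishes exactly on the product locus
\cite{Ig}. It equals $xy(z-2+z^{-1})$ times a unit along an open edge, and
$u_1u_2u_3$ times a unit at a corner. On a product exactly one even theta
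constant $\tau$ vanishes, and it does so to first order, with leading
coefficient $\eta^3(E_1)\eta^3(E_2)$.

The odd gradients vanish nowhere in the interior. On Jacobians this follows from
Rosenhain's formula, which writes $\nabla\theta\wedge\nabla\theta'$ as a product
of four even theta constants. There they span the six lines of differentials
with a double zero, as they do over $\CC$. On products they are $\eta^3$ times
an even theta constant times the invariant differential of one factor.

Let $\cW$ be the closure of $W_D$ in $\bX$, and let $\tW$ be the coarse space of
its normalization. Let $J$ be the union of the components of $\tW_k$ whose
generic point is the Jacobian of a smooth curve. In the interior we compute on
the cover of level $8$. This is harmless, because the quotient of a semistable
curve by a finite group is semistable \cite[Appendix]{Ry}: smooth points give
smooth points, and nodes whose branches are not exchanged give nodes.

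\section{The interior}\label{sec:interior}

In this section $p$ is odd.

\subsection{Jacobians}
Over the moduli space of curves $C$ of genus two with a Weierstrass point $P$,
let $\cL$ be the line of differentials with a double zero at $P$.

\begin{Lemma}\label{le:kappa}
The Gauss--Manin connection induces an isomorphism $\kappa$ from the tangent
bundle to $\Hom(\cL,\cH/\cL)$.
\end{Lemma}
\begin{proof}
We use the deformation complex of Hubbard and Masur \cite{HM}. First order
deformations of $(C,P,\omega)$ are classified by $\mathbb H^1$ of
$T_C(-P)\to\Omega_C(-2P)$, $\xi\mapsto d\langle\xi,\omega\rangle$. Contraction
with $\omega$ identifies this with the subcomplex $\cO_C(-3P)\to\Omega_C(-2P)$
of the de Rham complex, and the induced map on $\mathbb H^1$ is the derivative
of the class of $\omega$. Since $p\neq2$, the differential of the quotient
complex is surjective and its kernel is the constants. So the map on
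$\mathbb H^1$ is bijective. Now divide by the scalings of $\omega$.
\end{proof}

\begin{Prop}\label{prop:jac}
At Jacobian points the zero scheme of $\PTD$ is smooth over $R$.
\end{Prop}
\begin{proof}
At such a point only one factor $\vartheta$ vanishes, and its zero scheme is the
locus where the eigenline is the Weierstrass line of that characteristic.
Endomorphisms are rigid, so a tangent vector to the special fibre is determined
by its image under $\kappa$. This image lies in the line
$\Hom(\cL,\mathcal V/\cL)$, since $\mathcal V$ is horizontal. A divisor in $\cX$
whose special fibre has tangent spaces of dimension at most one is smooth.
\end{proof}

\subsection{Products of elliptic curves}
Suppose that $b\in I$ and $p^2\nmid N_b$. Let $Y_b$ be the completed modular
curve over $k$ classifying an elliptic curve with a subgroup of order $N_b/p$
and an even theta characteristic (equivalently, a point of order two). Its
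components cover the curves $X_0(N_b/pd^2)$ with total degree three. Let
$\theta$ be the corresponding theta constant, and let $\partial=y\,d/dy$ act on
expansions in the Tate parameter $y$. Then $\partial\theta/\theta$ is a modular
form of weight two on the ordinary locus.

\begin{Lemma}\label{le:zeros}
The zeros of $\partial\theta/\theta$ on the ordinary locus of the stack $Y_0(2)$
are simple. Counted with weights $2/|\mathrm{Aut}|$, there are $(p-3)/4$ of
them.
\end{Lemma}
\begin{proof}
Let $h_i=\partial\theta_i/\theta_i$ for the three even theta constants. Then
$h_i-h_j=\pm\theta_l^4/8$ vanishes nowhere, and Halphen's equations read
$\partial h_1=2(h_1h_2+h_1h_3-h_2h_3)$. On the Igusa curve, which is \'etale
over the ordinary locus, $\partial$ is a derivation. Since $\partial h_1\ne0$ at
a zero of $h_1$, this zero is simple.

The form $\theta^8$ has weight $4$, which is prime to $p$, and has no zeros
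outside the cusps. By \cite{Ka}, the product of $\partial\theta/\theta$ with the
Hasse invariant is therefore a form of weight $p+1$ which is non-zero at the
supersingular points. It has $(p+1)/4$ zeros on $X_0(2)$. At the two cusps
$\partial\theta/\theta$ begins with $1/8$ and with $y^{1/2}$, so exactly one of
these zeros is a cusp.
\end{proof}

\begin{Prop}\label{prop:prod}
At a product point of $\cW_k$ the factors can be ordered so that
$\ell=\Lie E_2$, and then $b\in I$. If $p^2\nmid N_b$, then $\tW$ is semistable
over these points and the part of $\tW_k$ lying over them is $Y_b$ minus its
cusps. The nodes are the ordinary zeros of $\partial\theta/\theta$, and the
second branch at each node belongs to $J$.
\end{Prop}
\begin{proof}
Let $P=\{\tau=0\}\subset\cX$ be the product locus, and let $(r_1,r_2)$ span
$\ell\subset\Lie E_1\oplus\Lie E_2$. On $P$, three of the theta derivatives are
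$r_1$ times a unit and three are $r_2$ times a unit. So we may assume that $r_1$
vanishes at our point and that $r_2=1$. Let $u$ and $u'$ be the maps induced by
$\phi$ and $\phi^\vee$ on Lie algebras, so that $uu'=N_b$, and put
$\beta=(b+\sD)/2$. By \eqref{eq:matrix} the equations for $\ell$ are
\begin{equation}\label{eq:eigen}
 u'=-\beta r_1,\qquad u\,r_1=\beta^\sigma .
\end{equation}
Hence $\beta^\sigma\in\fm$, that is, $b\in I$.

Assume that $p^2\nmid N_b$. On the curve $S\subset P_k$ where $r_1=0$ we have
$u'=0$. So $\phi^\vee$ is the Frobenius followed by an isogeny of degree
$N_b/p$, and $S$ classifies $E_2$ with a subgroup of this order. The three
derivatives $\vartheta$ which vanish on $S$ correspond to the even
characteristics of $E_2$. We show that each of them defines a smooth or nodal
curve over $R$. These curves are then normal and have disjoint generic fibres,
so locally their disjoint union is the normalization of $\cW$.

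At a supersingular point the deformation ring of $\phi$ is
$R[[u,u']]/(uu'-N_b)$ \cite[VI.6.9]{DR}. By \eqref{eq:eigen} the completed local
ring of $P$ is $R[[u,r_1]]/(ur_1-\beta^\sigma)$. Thus $\vartheta$ has non-zero
differential on $P_k$, and $\vartheta=0$ is smooth with special fibre $S$.

At an ordinary point $u$ is a unit, $P$ is smooth with special fibre $S$, and
$r_1=\beta^\sigma/u$ on $P$. Therefore
\[
 \vartheta=\beta^\sigma\cdot\unit+\tau f
\]
for some function $f$. The restrictions $f|_S=(\vartheta/\tau)|_S$ glue to a
section of $\ell^\vee$, a modular form of weight one in $E_2$. We compute it at
a cusp of $S$, where $r=(0,1)$ and $S$ is given by $z=1$. Applying $z\,d/dz$ at
$z=1$ to the series for $\vartheta$ and $\tau$ gives
$2\eta^3(x)\,\partial\theta(y)$ and $\eta^3(x)\eta^3(y)$, up to roots of unity.
So $f|_S$ is a unit times $\partial\theta/\theta$, and its zeros are simple by
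Lemma~\ref{le:zeros}. Where $f\ne0$ the curve $\vartheta=0$ is smooth. Where
$f=0$ the functions $\tau$ and $f$ are coordinates, and we get a node whose
branch $f=0$ is not contained in $P$.
\end{proof}

\section{The boundary}\label{sec:boundary}

For odd $p$ we call a region $v$ \emph{special} if $r(v)\in\fm$. By
\eqref{eq:ratio}, the region $v_1$ of the edge $[a,b,c]$ is special if and only
if $p\mid a$ and $b\in I$. If $p=2$ splits in $K$, we call $v$ special if
$r(v)\in4R$. In both cases $p\mid n(v)$. A corner contains at most one special
region, so the chains of distinct special regions are disjoint.

\begin{Prop}\label{prop:corner}
Let $(v_1,v_2,v_3)$ be a corner with $v_3$ special. Near it, $\cW_k$ is the
union of the edges containing $v_3$. If there are two such edges, each point of
$\tW$ over the corner is a node with one branch over each of them. If there is
only one, each point over the corner is smooth and lies on exactly one cusp.
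For odd $p$, no other corner lies on $\cW$.
\end{Prop}
\begin{proof}
For odd $p$, \eqref{eq:F3} shows that $F_i$ is a unit unless $v_i$ is special.
If $v_3$ is special, then $r_1-r_2=2r_1+r_3$ is a unit, and $\cW$ has the
equation
\[
 u_3=\varpi\cdot\unit,\qquad 0\neq\varpi\in\fm .
\]
For $p=2$ the same holds. Indeed $F_1$ and $F_2$ are units, $r(v)\in2R$ for all
$v\equiv v_3\pmod{2\Lambda}$, and $(r_1-r_2)/2$ is a unit, so we may divide
\eqref{eq:F3} by $4$.

The exponent $-v_1v_2$ of $u_3$ is $\gcd(n(v_1),n(v_2))$ times a primitive
element of $\Lambda^2$. This gcd is prime to $p$, since $n$ is a primitive form
and $p\mid n(v_3)$. So the unit can be absorbed by multiplying the toric
coordinates by units, and the equation becomes $u_3=\varpi$. After extending
$R$, its normalization is a disjoint union of toric curves over $R$, each
attached to the slice of the cone of the corner on which $u_3$ has the valuation
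of $\varpi$. If both edges contain $v_3$, this slice is a segment and we get a
node. Otherwise $(v_1,v_2)$ is an edge and $u_3$ is a unit along it. Then the
slice is a half-line, and we get a smooth point whose toric boundary is one
section.
\end{proof}

\begin{Cor}\label{cor:chain}
Over the chain of a special region there is a connected curve in $\tW_k$ which
contains the specializations of two cusps.
\end{Cor}
\begin{proof}
A component over an edge of the chain has points over both of its corners. At
each of them it either meets a component over the next edge or carries a cusp.
Continue in both directions to the two ends of the chain.
\end{proof}

\begin{Prop}\label{prop:edge}
Let $p$ be odd, and consider the open edge $[a,b,c]$.
\begin{itemize}
\item[(i)] If none of $v_1$, $v_2$, $v_1\pm v_2$ is special, then $p\nmid g$,
and $\cW_k$ meets the open edge in $g$ points, at which $z\ne1$. These points
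lie on $J$, and $\cW$ is smooth there with coordinate $t$.
\item[(ii)] If $v_1+v_2$ or $v_1-v_2$ is special, then $\cW$ does not meet the
open edge.
\item[(iii)] If $v_1$ is special, then $J$ does not meet the open edge. If
moreover $p^2\nmid N_b$, then $\tW$ is semistable over it, and the part of
$\tW_k$ over the edge is the smooth complete curve
\begin{equation}\label{eq:Fermat}
 X^c=z^{b-a}(1-z)^{2a}.
\end{equation}
Its points over $z=1$ are nodes, joining it to the cusps of $Y_b$ on this edge
at which $\theta\neq0$. The other cusps of $Y_b$ on this edge are smooth points,
each lying on one cusp of $W_D$.
\end{itemize}
\end{Prop}
\begin{proof}
If $p\mid g$, then $\pm b\in I$ and $v_1$ or $v_2$ is special. In cases (i) and
(ii), $F_1$ and $F_2$ are units by \eqref{eq:F1}, and the assertions follow from
\eqref{eq:F12} and \eqref{eq:st}.

In case (iii), $F_2$ is a unit. Modulo $\fm$, \eqref{eq:F1} and \eqref{eq:F12}
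show that $F_1$ and $F_{12}$ are units times $y(z-1)^2$ and $z-1$. So near the
open edge $\cW_k$ lies in the union of the boundary and the product locus.

Now let $p^2\nmid N_b$, so that $p\nmid c$. Then $F_{12}=0$ is smooth with
coordinate $t$. Its characteristics are those for which $\theta$ vanishes at the
cusp. Away from $z=1$, the equation $F_1=0$ reads
\[
 y=\frac{r_1^2}{4r_2^2}\,\frac{z}{(1-z)^2}\,\bigl(1+O(t)\bigr).
\]
Rescale $x$ and $y$ by constants and substitute in $x^cy^a=z^b$. The special
fibre becomes \eqref{eq:Fermat}, which is \'etale over $z\neq0,1,\infty$, so
this is the normalization. Near a point $s=s_0$ with $s_0^g=1$, put $t=t_1^2$
and $m=|c|/g$. Then $\vartheta_1^\pm=0$ has the form
$t_1^m\,s_1=r_1$, with $s_1=(s-s_0)\cdot\unit$. Its normalization is the node
$t_1s_2=r_1^{1/m}$, where $s_2^m=s_1$. One branch lies over the edge and the
other over $z=1$.
\end{proof}

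\section{The semistable reduction}\label{sec:ss}

\begin{Thm}\label{thm:ss}
Let $p$ be an odd prime whose square divides no $N_b$. For $R$ large enough,
$\tW$ is semistable and the cusps specialize to distinct smooth points. The
special fibre is the union of the following smooth curves, which need not be
connected:
\begin{itemize}
\item[(i)] the curve $J$;
\item[(ii)] the modular curves $Y_b$, for $b\in I$;
\item[(iii)] the Fermat quotients \eqref{eq:Fermat}, for the forms $[a,b,c]$ of
discriminant $D$ with $a>0>c$, $b\in I$ and $p\mid a$.
\end{itemize}
The curve $Y_b$ meets $J$ at the ordinary zeros of $\partial\theta/\theta$
outside the cusps, whose weighted number is $\frac{p-3}4\,\sigma_1(N_b/p)$. It
meets the Fermat quotients with the same $b$ at their points over $z=1$. The
Fermat quotients for $[a,b,c]$ and $[a,b+2a,*]$ meet at points over $z=0$ or
$\infty$. There are no other intersections.

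If $p\nmid2M(D)$, then $\tW$ is smooth and the cusps are disjoint, already over
the integers of $\widehat{\QQ_p^{\rm nr}}(\sD)$.
\end{Thm}
\begin{proof}
Propositions \ref{prop:jac}, \ref{prop:prod}, \ref{prop:corner} and
\ref{prop:edge} cover all points of $\bX_k$. The number of nodes comes from
Lemma~\ref{le:zeros}, since the stack $Y_b$ is \'etale of degree
$\sigma_1(N_b/p)$ over $Y_0(2)$ outside the cusps. If $p\nmid 2M(D)$, then $I$
is empty and only Propositions \ref{prop:jac} and \ref{prop:edge}(i) occur.
These need no extension of $R$.
\end{proof}

{\bf The example $D=53$.} The numbers $N_b$ are $13$, $11$, $7$ and $1$. For
$p=7,11,13$ the special fibre consists of $J$, one copy of $X_0(2)$, and one
rational Fermat quotient attached to $X_0(2)$ at a single point. The curves $J$
and $X_0(2)$ meet in one, two and three points respectively. If $J$ is
connected, the dual graph thus has $0$, $1$ and $2$ independent loops. As a
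check, the model of $\bW_{53}$ in \cite{KM} can be written
\begin{multline*}
 Y^2=36X^6+1604X^5+33009X^4+403248X^3\\+3111958X^2+14289556X+30847501 .
\end{multline*}
The sextic is squarefree modulo $7$, has one double root modulo $11$, and is
$10\,(X^3+10X^2+6X+7)^2$ modulo $13$. This gives the predicted numbers of loops.

\part*{Part II: The bad primes}

By Theorem~\ref{thm:ss}, the marked curve has potentially good reduction when
$p\nmid 2M(D)$. We now prove the converse, for the marked curve in
\S\ref{sec:marked} and for the unmarked curve in \S\ref{sec:compact}. The second
proof rests on the estimate in \S\ref{sec:small}.

\section{The curve with its cusps}\label{sec:marked}

\begin{Thm}\label{thm:marked}
Let $D>17$. The curve $\bW_D$ marked by its cusps has potentially good reduction
at $p$ if and only if $p\nmid2M(D)$.
\end{Thm}

We first need to know that $\cW$ contains modular curves for $p=2$ as well.
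Write $N_b=2^jm$ with $m$ odd. Consider the ordinary products \eqref{eq:matrix}
over $k$ for which $\phi$ is a cyclic isogeny of degree $m$ followed by the
$j$th power of Frobenius. Their closure $T_b\subset\bX_k$ is an irreducible
curve, an image of $X_0(m)$. By the Tate uniformization it contains the branch
$z=1$ on each of the edges $[1,b,-N_b]$ and $[m,b,-2^j]$. Curves $T_b$ with
different $|b|$ are disjoint.

\begin{Lemma}\label{le:two}
Let $p=2$. Then $\cW$ contains $T_b$ or $T_{-b}$. If $2$ does not split in $K$,
then $\cW$ contains $T_b$ and is smooth at the point $z=1$ of both edges above,
and a cusp passes through each of these points.
\end{Lemma}
\begin{proof}
Both edges have $g=1$. If $2$ splits, choose the sign of $b$ so that $r_2\in\fm$
on the first edge. Then $F_{12}\equiv(z-1)\cdot\unit\pmod\fm$ by \eqref{eq:F12}.
So $F_{12}=0$ is flat over $R$, and $\cW$ contains a branch of $T_b$.

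If $2$ does not split, the valuation of $r(v)$ for $v\notin2\Lambda$ is at most
half that of $2$. Hence it depends only on $v$ modulo $2\Lambda$. So $F_1/r_1^2$
and $F_2/r_2^2$ are units, and $F_{12}/(r_1+r_2)^2$ is integral. Since
$4r_1r_2/(r_1+r_2)^2\in\fm$, this last series is congruent to
$(z-1)\cdot\unit$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:marked}]
Let $p\mid 2M(D)$, and suppose that the marked curve has potentially good
reduction. Let $\cC$ be the smooth marked model of a component of $\bW_D$, let
$\cS$ be a model dominating both $\cC$ and the corresponding component of $\tW$,
and let $\Xi\subset\cS$ be the strict transform of $\cC_k$. If a connected curve
$Z\subset\tW_k$ contains the specializations of two cusps of this component,
then its preimage in $\cS$ is connected and maps onto $\cC_k$. So $Z$ contains
the image of $\Xi$. In particular:
\begin{itemize}
\item[$(*)$] no connected component of $\tW_k$ contains two disjoint connected
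curves which each contain the specializations of two cusps.
\end{itemize}

\emph{Odd $p$.} Let $\delta\in\{1,2\}$ be the number of components of $W_D$. If
$\delta=2$, then all $N_b$ are even. For $b\in I$, each divisor $a$ of $N_b$
with $p\mid a$ gives a special region with $|n(v)|=a$. If $N_b\neq\delta p$,
there are more than $\delta$ such divisors, and Corollary~\ref{cor:chain}
contradicts $(*)$.

So $N_b=\delta p$ for all $b\in I$, and Theorem~\ref{thm:ss} applies. Take a
special region with $|n(v)|=\delta p$. Every edge of its chain has $c=-1$. The
curve $Z$ over the chain therefore consists of projective lines, each with
exactly three points which are nodes or cusps. On the other hand each component
of $W_D$ has at least four cusps. Indeed, with $d(\cdot)$ the number of
divisors, the number of edges is $\frac12\sum_b d(N_b)$. This is at least
$d(N_1)+d(N_3)\ge4$ for odd $D\geq21$, at least $d(N_2)+d(N_4)\ge4$ for even
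$D\ge24$, and at least $d(N_1)+d(N_3)+d(N_5)\ge8$ if $\delta=2$. So $\cC$ is the
stable marked model and is a contraction of the semistable one. Then $\Xi$ is
one of the lines of $Z$, and $\cC$ has at most three cusps, a contradiction.

\emph{$p=2$ and $D\equiv1\pmod8$.} Since $D\ge33$, there is a $b$ with $|b|\le7$,
$b^2<D$ and $8\mid N_b$. Choose its sign so that $(b+\sD)/2$ is a unit. By
\eqref{eq:ratio}, the region $v_1$ is special for both edges $[4,b,*]$ and
$[8,b,*]$. To contradict $(*)$ it remains to see that the two curves given by
Corollary~\ref{cor:chain} have the same spin. Let $\fq$ be the prime of $\cO$
with $\fq^\sigma\subset\fm$. The spin is the parity of the restriction to
$A[\fq]$ of the quadratic form on $A[2]$ given by the vanishing characteristic
\cite[\S5]{McM}. On $\Hom(\Lambda,\pm1)\subset A[2]$ this quadratic form is
evaluation at $\mu$. For both curves $\mu$ is the class of a special region, so
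$\mu\in\fq\Lambda/2\Lambda$. The form is then trivial on the non-zero element of
$\Hom(\Lambda/\fq\Lambda,\pm1)\subset A[\fq]$, so its restriction is even in
both cases.

\emph{$p=2$ and $D\not\equiv1\pmod8$.} Here $W_D$ is irreducible and no $N_b$ is
divisible by $4$. Take $b=1,3$ for odd $D$, take $b=2,4$ for even $D\ge28$, and
take $b=0,2$ for $D=24$. In each case $m>1$, and the edges $[1,b,-N_b]$ and
$[m,b,-2^j]$ are distinct. By Lemma~\ref{le:two} there is a single component of
$\tW_k$ over $T_b$, and it carries two cusps. The two values of $b$ contradict
$(*)$.
\end{proof}

\section{Components of small degree}\label{sec:small}

In this section $p>5$ divides $M(D)$, and implied constants are absolute. Let
$C$ be the normalization of a component of $J$ which is generically ordinary. By
\S\ref{sec:boundary} it meets the boundary only as in
Proposition~\ref{prop:edge}(i). We call these points its cusps, and give a cusp
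on the edge $[a,b,c]$ the weight $w=(a+|c|)/g$, which is the order of $xy$
there. Degrees on $C$ are meant in the orbifold sense: they are computed on a
component $\widetilde C$ of the cover of level $8$, which is tame, and divided
by the degree of the cover. Put
\[
 d=\deg\cE,\quad d_1=\deg\cL,\quad d_2=d-d_1,\quad
 -\chi(C)=\deg\Omega_C(\log\text{cusps}).
\]

\begin{Lemma}\label{le:deg}
The curve $C$ has a cusp, and we have $d_1\ge0$, $d_2>0$ and $\sum w\le10d$. If
some cusp lies on an edge with $p\nmid ac$, then $d\le-\chi(C)$.
\end{Lemma}
\begin{proof}
Since $p$ is not inert, the Verschiebung gives a non-zero map $\cL\to\cL^p$, so
$d_1\ge0$. Also $d>0$, because $\det\cE$ is ample on the minimal
compactification. The gradient $\nabla\theta$ of the characteristic which
vanishes on $C$ is a section of $\cL\otimes(\det\cE)^{1/2}$. It has no zeros in
the interior and has order $w/8$ at a cusp. Hence $\sum w=8d_1+4d>0$. The form
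$\chi_{10}$ gives $\sum w\le10d$, and so $d_2\ge d/4$. Finally, the
Kodaira--Spencer map $\cE\to\cE^\vee\otimes\Omega_C(\log)$ has residue
${\rm diag}(a/g,|c|/g)$ at a cusp. If $p\nmid ac$, its determinant is non-zero,
and $2d\le-2\chi(C)$.
\end{proof}

\begin{Prop}\label{prop:interp}
Let $B\ge1$. Suppose that $m$ distinct generically ordinary components $C_i$ of
$J$ satisfy $-\chi(C_i)\le B$ and have a cusp on the same edge $[a,b,c]$, with
$p\nmid ac$. Then $\min(m,p)=O(B^3)$.
\end{Prop}

We use a polynomial of least degree vanishing on the curves, as Guth and Katz do
in \cite{GK}.

\begin{proof}
We may assume that $m\le p$. Let $\overline\cA$ be the Igusa compactification of
the Siegel threefold of level $8$, let $\cM$ be its Jacobian locus and $\Delta$
the complement. The bundle $\cH$ extends to $\overline\cA$, and its connection
has logarithmic poles along the boundary, with nilpotent residues \cite{FC}. The
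Rosenhain invariants $\rho_1,\rho_2,\rho_3$ are \'etale coordinates on $\cM$.
All of this is defined over $\ZZ[\frac12,\zeta_8]$, so the orders of the poles
of the $\rho_j$ and of $\kappa^{\pm1}$ along $\Delta$ are bounded independently
of $p$. By Lemma~\ref{le:deg}, the degrees of $\Delta$, $\cL$, $\cE/\cL$ and
$\Omega(\log)$ on $\widetilde C_i$ are non-negative and $O(B)$. Since $\cH$ is
an iterated extension of $\cL$, $\cE/\cL$ and their duals, every subbundle of
$\cH$ on $\widetilde C_i$ has degree at most $O(B)$.

The given cusps have the same coordinates $(x,y,z)=(0,0,z_0)$, with $z_0\ne1$.
Choose a point of $\overline\cA_k$ over this point. Keep the vector
$r=(r_1,r_2)\in(k^\times)^2$ of the edge fixed, and regard $x,y,z$ as
independent. By \eqref{eq:F12}, one factor $\vartheta$ of $F_{12}$ defines a
smooth formal surface $H$ through our point, with coordinates $x^{1/8}$ and
$y^{1/8}$. We choose the $\widetilde C_i$ so that their branches at the given
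cusps lie on $H$. These $m$ branches are distinct, because $\Spec k[\Lambda^2]$
embeds in the torus with coordinates $x,y,z$.

\emph{The auxiliary polynomial.} The polynomials of degree at most $n$ in the
$\rho_j$ form a space of dimension greater than $n^3/6$. Vanishing on
$\widetilde C_i$ imposes $O(nB)$ conditions. So a non-zero polynomial $f$ of
least degree vanishing on all $\widetilde C_i$ has degree
\begin{equation}\label{eq:n}
 n=O(\sqrt{mB}).
\end{equation}
It is not a $p$th power, so it has a non-zero partial derivative. By minimality
$df$ is not identically zero along one of the curves, which we call
$\widetilde C$.

On $H$, the power series $(xy)^{O(n)}f$ vanishes on $m$ distinct branches. It
therefore lies in the $m$th power of the maximal ideal. The vector fields
$\xi=x\partial_x$ and $\xi=y\partial_y$ of $H$ preserve this ideal. So on
$\widetilde C$ both functions $\xi f$ vanish at the cusp to order at least
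$m-O(nB)$.

\emph{An almost horizontal subbundle.} Let $\cL$ on $\cM$ be the Weierstrass
line of the characteristic of $\vartheta$. On $\widetilde C$ it is the
eigenline. By Lemma~\ref{le:kappa} and the symplectic form on $\cH$, the form
$df$ corresponds to a section $\psi$ of $\cL^\perp\otimes\cL\subset\cH\otimes\cH$
with poles of order $O(n)$ along $\Delta$. On $\widetilde C$ let
$\cN\subset\cL^\perp$ be the line subbundle of $\cH$ such that $\psi$ is a
rational section of $\cN\otimes\cL$. Then $\deg\cN\geq-O(nB)$. As
$\deg\cN\le O(B)$, the order of $\psi$ at the cusp is $O(nB)$ in absolute value.

Near our point $\cH$ has a symplectic basis $\omega_1,\omega_2,\eta_1,\eta_2$,
in which the $\omega_j$ span $\cE$, the $\eta_j$ are horizontal, and
\[
 \nabla\omega_1=\eta_1\frac{dx}x+\eta_2\frac{dz}z,\qquad
 \nabla\omega_2=\eta_1\frac{dz}z+\eta_2\frac{dy}y .
\]
On $H$ the line $\cL$ is spanned by $\omega=r_2\omega_1-r_1\omega_2$, which has
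constant coefficients. So the two sections $\nabla_\xi\omega$ lie in the
Lagrangian subbundle $U=\langle\eta_1,\eta_2\rangle$. They form a basis of it,
since their values at the origin are $r_2\eta_1$ and $-r_1\eta_2$. Write
$\psi=\psi_0\otimes\omega$, so that $\langle\psi_0,\nabla_\xi\omega\rangle=\xi f$.
It follows that $\cN$ is orthogonal to $U$ to order $m'=m-O(nB)$ at the cusp. It
is also orthogonal to $\omega$. Hence it agrees to order $m'$ with the
horizontal line $U\cap\omega^\perp$, which is spanned by $r_1\eta_1+r_2\eta_2$.

\emph{Conclusion.} The map $\cN\to(\cH/\cN)\otimes\Omega(\log)$ induced by
$\nabla$ vanishes to order $m'$ at the cusp. If it is non-zero, the degree
bounds above give $m'\le O(nB)$. The same holds trivially if $m'\le0$. In the
remaining case $\cN$ is horizontal. Its residues are nilpotent, hence zero, and
so $p$ divides $\deg\cN$. At the cusp $\cN$ is not contained in $\cE$, so the
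map $\cN\to\cL^\perp/\cE\cong(\cE/\cL)^\vee$ is non-zero. Since $d_2>0$, we get
$\deg\cN<0$, and therefore $m\le p\le-\deg\cN=O(nB)$. In all cases $m=O(nB)$,
and \eqref{eq:n} gives $m=O(B^3)$.
\end{proof}

\section{The unmarked curve}\label{sec:compact}

\begin{Thm}\label{thm:compact}
There is an effective constant $D_0$ such that, for $D>D_0$, the curve $\bW_D$
has potentially good reduction at $p$ if and only if $p\nmid2M(D)$.
\end{Thm}
\begin{proof}
Let $D$ be large, let $p\mid2M(D)$, and suppose that $\bW_D$ has potentially
good reduction. Choose a regular semistable model $\cS$ dominating $\tW$. Its
dual graph is a forest. Each of its one or two trees has exactly one component
of positive genus, and this genus is $\gg D^{3/2}$. Recall that $X_0(m)$ has
positive genus for $m>25$.

\emph{Step 1: $p=2$.} There are three values $0<b\le11$ with $4\nmid N_b$. For
$D\not\equiv1\pmod8$ all $b$ have this property, and for $D\equiv1\pmod8$ one
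can take $1,7,9$ or $3,5,11$. For these $b$ the odd part $m$ of $N_b$ exceeds
$25$. Since $b\neq0$, the factors $E_1$ and $E_2$ are distinguished, so the
function field of $T_{\pm b}$ contains $j(E_1)$ and $j(E_2)$. It therefore
contains a field isomorphic to that of $X_0(m)$. By Lemma~\ref{le:two} and
L\"uroth's theorem, $\cS_k$ has three components of positive genus, a
contradiction.

\emph{Step 2: reduction to large $p$.} Now let $p$ be odd. If $b\in I$ and
$p^2\mid N_b$, then $p\nmid b$, because $D$ is fundamental. Moving $b$ by $2p$
in the direction of the origin gives $b'\in I$ with
$N_{b'}=N_b+p|b|-p^2$, which is not divisible by $p^2$. So there is always a
$b\in I$ with $p^2\nmid N_b$, and we fix one of least absolute value. It
satisfies $|b|\le2p$.

If $m=N_b/p>25$, then $Y_b$ has a component covering $X_0(m)$ with degree at
most three. Its genus is positive and $O(D\log D)$. This is impossible, by
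Proposition~\ref{prop:prod}. Hence $D-4p^2\le4N_b\le100p$, and so
$p\geq\sD/4$. In particular $I$ has at most five elements.

\emph{Step 3: many components.} Fix $\ve=1/20$. A component of $Y_b$ has at
least $(p-3)/4$ nodes with $J$. As the dual graph has no loops, these lie on
distinct components of $J$, which are generically ordinary. We discard the at
most two that are not rational. We also discard those with a cusp on an edge
with $p\mid ac$. There are $O(D^\ve)$ such edges, and on those which meet $J$ we
have $p\nmid g$, so $g^2\le D/4p\leq\sD$. Thus only $O(D^{1/4+\ve})$ components
are lost. Let $\Sigma$ be the remaining set, so that $|\Sigma|\gg\sD$.

For $C\in\Sigma$ let $s(C)$ be the number of its cusps and $s_0(C)$ the number
of those with $w<20$. Let $e(C)$ be the number of its other points which are
products or have automorphisms other than $\pm1$. Then $-\chi(C)\le s+e$. By
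Lemma~\ref{le:deg}, $20(s-s_0)\le\sum w\le10(s+e)$. Hence
\begin{equation}\label{eq:chi}
 -\chi(C)\le2\bigl(s_0(C)+e(C)\bigr).
\end{equation}

\emph{Step 4: most of them have small degree.} We bound the sum over $\Sigma$ of
the right-hand side of \eqref{eq:chi}.

Given $a'=a/g$ and $c'=|c|/g$, the equation $D=b^2+4a'c'g^2$ has $O(D^\ve)$
solutions, uniformly in $a'c'$. So
\begin{equation}\label{eq:edges}
 \text{the number of edges with $w\le B$ is }O(B^2D^\ve).
\end{equation}
Since $g\le\sD$, we get $\sum s_0(C)=O(D^{1/2+\ve})$.

At a Jacobian point with extra automorphisms, $\cW$ is smooth and the stabilizer
has order prime to $p$. Its action can be linearized, so the point lifts to an
elliptic point of $W_D$. By \S\ref{sec:known}(c) there are $O(D^{1/2+\ve})$ such
points.

To count product points, call a connected component of the union of the
components of $\tW_k$ not in $J$ a \emph{cluster}. The divisor of $\chi_{10}$ on
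$\tW$ is supported on the clusters and the cusps, so every product point of $J$
lies on a cluster. The preimages of the clusters in $\cS$ are disjoint subtrees.
A forest has fewer edges than vertices, so the curves in $\Sigma$ have in total
at most $|\Sigma|$ plus the number of clusters product points.

Every cluster contains the specialization of a cusp. Otherwise the part $Z$ of
${\rm div}(\chi_{10})$ on $\cS$ lying over it would satisfy
$Z\cdot{\rm div}(\chi_{10})=Z^2<0$, whereas $\det\cE$ is nef. By
Proposition~\ref{prop:edge}(i), a cusp which specializes to a cluster lies on an
edge which belongs to the chain of a special region or is adjacent to one of its
ends. Since $|I|\le5$, there are $O(D^\ve)$ such edges. So there are
$O(D^{1/2+\ve})$ clusters.

Altogether $\sum(s_0+e)=O(|\Sigma|\,D^\ve)$. By \eqref{eq:chi}, at least half of
the curves in $\Sigma$ satisfy $-\chi(C)\le B$ for some $B=O(D^\ve)$.

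\emph{Step 5: the contradiction.} By Lemma~\ref{le:deg} each of these curves has
a cusp, of weight at most $10B$. By \eqref{eq:edges}, some edge carries cusps of
$\gg D^{1/2-3\ve}$ of them. Proposition~\ref{prop:interp} now gives
$D^{1/2-3\ve}=O(D^{3\ve})$, which is false for large $D$. All the constants used
are effective.
\end{proof}

\begin{Cor}\label{cor:Q}
For $D>D_0$, the curve $\bW_D\otimes\QQ_p$ has a smooth proper model over
$\ZZ_p$ if and only if $p\nmid2DM(D)$.
\end{Cor}
\begin{proof}
We may take $D_0$ so large that all components have genus at least two. If
$p\nmid2DM(D)$, Theorem~\ref{thm:ss} gives a smooth model over an unramified
extension, and it descends because the minimal regular model is unique. If
$p\mid 2M(D)$, apply Theorem~\ref{thm:compact}.

There remains the case $p\mid D$, $p\nmid2M(D)$. Then $D$ is odd, since
$N_0=D/4$ for even $D$. A smooth model over $\ZZ_p$ would become isomorphic to
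$\tW$ over $R$, so the cusps would have distinct specializations. The inertia
group permutes the cusps and acts trivially on the special fibre, so it would
fix each of them. But consider the cusp on the edge $[1,1,-N_1]$. Its stable
curve is $\PP^1$ with two pairs of points identified, and by \eqref{eq:F12} the
cross-ratio of these points is
\[
 z_0^{\pm1},\qquad z_0=\Bigl(\frac{1-\lambda}{1+\lambda}\Bigr)^2,\qquad
 \lambda=\frac{1+\sD}2 .
\]
Since $\lambda^\sigma$ is not one of $\pm\lambda^{\pm1}$, the invariant
$z_0+z_0^{-1}$ generates $K$. This field is ramified at $p$, a contradiction.
\end{proof}

{\bf Open problem.} Does $J$ have at most one component in each component of
$\tW$? If so, Theorem~\ref{thm:ss} would give the dual graph of the reduction
completely, and Steps 3 to 5 above could be replaced by counting nodes.

\end{document}
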